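# Global Weak Solutions in Finite-Strain Viscoelasticity without Higher Gradients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the Eulerian equations of finite-strain viscoelasticity, for periodic data of arbitrary size in two and three dimensions. The viscous stress is Newtonian, hence frame-indifferent. No higher gradients or stress diffusion are added, and the stored energy needs no convexity of any kind. For Kelvin–Voigt solids we treat energies up to the growth of Hencky's. In the presence of Maxwell creep, however slow, the shear energy may be any nonnegative $C^2$ function. The results cover both compressible and incompressible materials. Polynomial growth without creep is not covered.

## 1. Introduction

Soft tissues, gels and rocks can undergo large deformations while both storing and dissipating energy. A basic model couples the density $\rho$, the velocity $v$ and the elastic deformation gradient $F$ through

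$$
\left\{\begin{aligned}
&\partial_t\rho+\nabla\cdot(\rho v)=0,\\
&\partial_t(\rho v)+\nabla\cdot(\rho v\otimes v)=\nabla\cdot\big(\rho\,\tau(F)-p(\rho)I+\mathbb V(\nabla v)\big),\\
&\partial_tF+v\cdot\nabla F=\big(\nabla v-\kappa(\rho)\tau(F)\big)F .
\end{aligned}\right.\tag{1.1}
$$

Here $\tau(F)=DW(F)F^\top$ derives from a stored energy $W$, and $\mathbb V(\nabla v)=\mu(\nabla v+\nabla v^\top)+\lambda(\nabla\cdot v)I$. For $\kappa=0$ this is a Kelvin–Voigt solid. For $\kappa>0$ the material creeps, as in the Jeffreys and Giesekus rheologies.

Global existence for large data in frame-indifferent theories of this kind is a long-standing problem in more than one dimension; see Ball [2]. The energy controls no derivative of $F$, while the stress depends on $F$ nonlinearly and non-monotonically. Earlier work falls into three groups.

**Lagrangian description.** If the viscous stress is linear in the referential velocity gradient, weak solutions exist for non-convex energies [18]. Such stresses violate frame indifference [1]. For frame-indifferent viscosities, measure-valued solutions were found in [14]. Weak solutions are known when the energy contains second gradients of the deformation [4, 25].

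**Eulerian description.** Global solutions exist near equilibrium [20, 21, 26]. For large data, Roubíček [27] relies on a higher-order viscosity. The work closest to ours is that of Ciampa, Giusteri and Soggiu [11], who study the incompressible model with logarithmic stress. They obtain solutions in a generalised class, called charted weak solutions, introduced to cope with the tensorial transport equation.

**Rate-type fluids.** For incompressible fluids with particular energies and relaxation laws, weak solutions were constructed by propagating defect measures along the flow [23, 24]. See [9, 10] for the Giesekus model. The compressible results [3, 8] use stress diffusion.

**Goal of this work.** We prove two existence results for (1.1) as it stands.

1. **Solids.** For $\kappa=0$, global weak solutions exist for stored energies with growth up to that of Hencky's energy.
2. **Creeping materials.** For $\kappa>0$, they exist without any growth condition on $W$.

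As far as we know, the first is the first large-data existence theorem for weak solutions of a frame-indifferent Kelvin–Voigt solid in several dimensions without higher gradients.

The strategy has a parallel in the analysis of tissue growth by Dębiec, Mandal and Schmidtchen [13], which builds on [12]. There, a continuum of phenotypes is carried by one velocity and is only weakly compact. Strong convergence of the velocity follows by subtracting the entropy balance of the limit from that of the approximations, because the viscous law gives the difference a sign.

Here the Young measure of $(\rho,F)$ is analogous to the phenotype distribution. We compare the limit of the balance law for a nonlinear quantity with the balance law for that quantity evaluated at the limit. Viscosity again supplies the sign. The new ingredient is the choice of quantity: a variance on a bounded set of states, plus the true stored energy outside that set. This is what removes convexity.

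We borrow the effective-flux test functions and pressure estimates of [16, 17, 22], and a quadratic form in the spirit of H-measures [29]. Energy balances were compared in a related way by Bresch and Burtea [6]. Weights that discard exceptional trajectories appear in [7, 24].

Section 2 states the results. Section 3 constructs approximate solutions, Section 4 proves their compactness, and Section 5 passes to the limit. Section 6 lists what remains open.

## 2. Notation, definitions, and main results

### 2.1. Notation

Let $d\in\{2,3\}$, $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, $T>0$ and $Q=(0,T)\times\mathbb T^d$. We abbreviate $L^a(0,T;L^b(\mathbb T^d))$ to $L^aL^b$, and likewise for Sobolev spaces. We set $(\nabla v)_{ij}=\partial_jv_i$ and take divergences row by row. The viscosities satisfy $\mu>0$ and $2\mu+d\lambda\ge0$. The set of $d\times d$ matrices with positive determinant is $GL^+$.

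**Constitutive laws.** We assume the following.

- **(H1)** $W\in C^2(GL^+)$ and $W\ge0$.
- **(H2)** $p\in C^1([0,\rho_*))$, $p\ge0$, and $p(s)=O(s^2)$ as $s\to0$. Near $\rho_*$, one of two behaviours holds:
  - *power law:* $\rho_*=\infty$, $p\asymp s^\gamma$ and $|p'|\le Cs^{\gamma-1}$, with $\gamma\ge2$;
  - *compaction law:* $\rho_*<\infty$, $p\asymp(\rho_*-s)^{-\alpha}$ and $|p'|\le C(\rho_*-s)^{-\alpha-1}$, with $\alpha>3$.
- **(H3)** $\kappa\in C^1([0,\rho_*))$ and $0\le\kappa(s)\le C(1+s)$.
- **(H4)** With $\psi(s)=\int_0^sp(r)r^{-2}\,dr$, for all $s$ and $F$,
$$(1+s)|\tau(F)|^2\le C\big(1+W(F)+\psi(s)+\kappa(s)|\tau(F)|^2\big).$$

The pressure need not be monotone. The system is frame-indifferent whenever $W$ is, but the proofs do not use this.

**States.** Let $Z=(0,\rho_*)\times GL^+$, with points $z=(\varrho,F)$, and let $\hat Z=Z\cup\{\infty\}$ be its one-point compactification. For $\delta\in[0,1]$ put

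$$H=W+\psi,\qquad S=\varrho\tau,\qquad \Sigma=S-pI,\qquad \xi_\delta=\varrho\kappa|\tau|^2+\delta p^2 .$$

Vacuum is identified with $z=\infty$. There we assign the value zero to $p$, to every function carrying a factor $\varrho$, and to every compactly supported function.

For $f\in C^1(Z)$ define

$$\mathcal Lf=D_Ff\,F^\top-\varrho\,\partial_\varrho f\,I,\qquad \mathcal R_\delta f=\kappa\,(D_Ff\,F^\top):\tau+\delta p\,\varrho\,\partial_\varrho f .$$

These first-order operators satisfy

$$\varrho\,\mathcal LH=\Sigma,\qquad \varrho\,\mathcal R_\delta H=\xi_\delta.\tag{2.1}$$

**Cut-off functions.** Set

$$\sigma(F)=\log(|F|^2+|F^{-1}|^2),\qquad \Lambda=\sigma+\log(\varrho+\varrho^{-1})+\log(1+\psi).$$

The sublevel sets of $\Lambda$ are compact in $Z$. Let $\chi_R=\chi(\Lambda/R)$, where $\chi$ is smooth, takes values in $[0,1]$, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$.

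We have $|D\sigma\,F^\top|\le C$. By (H2), the function $\ell=\varrho+p/(1+\psi)$ satisfies $\ell^2\le C(1+\varrho\psi)$. Moreover, $\varrho|\mathcal L\Lambda|\le C\ell$ and $\varrho|\mathcal R_\delta\Lambda|\le C(\varrho\kappa|\tau|+\delta p\ell)$. With $Y_\delta=1+\varrho H+\xi_\delta$, hypotheses (H3) and (H4) therefore give

$$\varrho^2+\varrho|\tau|^2+|S|^2\le CY_\delta,\qquad \varrho|\mathcal L\chi_R|\le \frac CR Y_\delta^{1/2},\qquad \varrho|\mathcal R_\delta\chi_R|\le \frac CRY_\delta.\tag{2.2}$$

**Initial data.** We take measurable $\rho^{\rm in}:\mathbb T^d\to[0,\rho_*)$, $F^{\rm in}:\mathbb T^d\to GL^+$ and $v^{\rm in}:\mathbb T^d\to\mathbb R^d$ with

$$\int\rho^{\rm in}\,dx>0,\qquad \int\rho^{\rm in}\big(1+|v^{\rm in}|^2+H(z^{\rm in})+\sigma(F^{\rm in})\big)\,dx<\infty.\tag{2.3}$$

A sequence of data is called *convergent* if all of the following hold:

- $\rho^{\rm in}_n\to\rho^{\rm in}$ in $L^1$ and almost everywhere;
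- $F^{\rm in}_n\to F^{\rm in}$ almost everywhere on $\{\rho^{\rm in}>0\}$;
- $\sqrt{\rho_n^{\rm in}}\,v^{\rm in}_n\to\sqrt{\rho^{\rm in}}\,v^{\rm in}$ in $L^2$;
- $\int\rho_n^{\rm in}H(z_n^{\rm in})$ and $\int\rho_n^{\rm in}\sigma(F_n^{\rm in})$ converge to their values for the limit data.

**Approximate systems.** Let $X_N$ be the space of vector-valued trigonometric polynomials with frequencies $|k|\le N$. Let $\Phi_N$ be the Fourier multiplier with symbol $\Phi(k/N)$, where $\Phi\in C_c^\infty(B_1)$ is even, takes values in $[0,1]$, and equals $1$ near the origin. For $N=\infty$, let $\Phi_N$ be the identity and $X_N$ the space of all smooth fields. We always write $w=\Phi_Nv$.

**Definition 2.1 (Weak solutions).** A *$(\delta,N)$-solution* is a measurable triple $(\rho,F,v)$ on $Q$ with $0\le\rho<\rho_*$, $F\in GL^+$, $v\in L^2H^1$ and $\Sigma(z)\in L^1(Q)$. If $N<\infty$, we also require $v(t)\in X_N$. The triple must have the following properties.

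First, for every $b\in C_c^1(Z)$,

$$\partial_t\rho+\nabla\cdot(\rho w)=-\delta\rho p,\tag{2.4}$$

$$\partial_tb(z)+\nabla\cdot(b(z)w)=(\mathcal Lb+bI)(z):\nabla w-\mathcal R_\delta b(z),\tag{2.5}$$

in distributions on $[0,T)\times\mathbb T^d$, with initial values $\rho^{\rm in}$ and $b(z^{\rm in})$.

Second, for every smooth $\phi$ with values in $X_N$ that vanishes near $t=T$,

$$\int_Q\rho v\cdot\big(\partial_t\phi+(w\cdot\nabla)\phi-\delta p\,\phi\big)+\int\rho^{\rm in}v^{\rm in}\cdot\phi(0)=\int_Q\mathbb V(\nabla v):\nabla\phi+\Sigma(z):\nabla\Phi_N\phi.\tag{2.6}$$

Third, with $E=\int\rho(\frac12|v|^2+H)\,dx$, for almost every $t$,

$$E(t)+\int_0^t\!\!\int\Big(\mathbb V(\nabla v):\nabla v+\xi_\delta+\frac\delta2\rho p|v|^2\Big)\le E^{\rm in}.\tag{2.7}$$

A *weak solution* of (1.1) is a $(0,\infty)$-solution. In the *incompressible version* of this definition, $\rho\equiv1$, $\delta=0$, and both $v$ and the elements of $X_N$ are divergence-free.

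Equation (2.5) is the renormalised form of the first and third equations in (1.1). It is equivalent to them for smooth solutions with positive density. Some such form is necessary, because Hencky's energy controls only the logarithm of the stretch.

### 2.2. Main results

We begin with the two lemmas on which the theorems rest.

**Lemma 2.2 (Approximate solutions).** *Let $z^{\rm in}:\mathbb T^d\to Z$ be smooth, $N<\infty$ and $v^{\rm in}\in X_N$. For small $\delta>0$, and also in the incompressible version, there is a $(\delta,N)$-solution with*

$$\big\|\rho(1+|v|^2+H+\sigma)\big\|_{L^\infty L^1}+\|v\|_{L^2H^1}+\big\|\xi_\delta+\delta\rho p|v|^2\big\|_{L^1(Q)}\le C.\tag{2.8}$$

*The constant and the admissible range of $\delta$ are independent of $N$. They depend on the data only through a positive lower bound for the first integral in (2.3) and an upper bound for the second.*

**Lemma 2.3 (Compactness).** *Let $(\rho_n,F_n,v_n)$ be $(\delta_n,N_n)$-solutions with convergent data, satisfying (2.8) uniformly. Assume one of the following:*

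- *(I) $\delta_n=\delta>0$, and $N_n\to\infty$ through finite values;*
- *(II) $\delta_n\to0$, $N_n=\infty$, and $p(\rho_n)$ is bounded in $L^q(Q)$ for some $q>1$;*
- *(III) the solutions are incompressible, and $N_n\to\infty$ through finite values.*

*Then, along a subsequence,*

$$v_n\rightharpoonup v\ \text{ in }L^2H^1,\qquad \rho_n\to\rho,\quad \Sigma(z_n)\to\Sigma(z)\ \text{ in }L^1(Q),$$

*and $(F_n,v_n)\to(F,v)$ almost everywhere on $\{\rho>0\}$. The limit is a $(\delta,\infty)$-solution with $\delta=\lim\delta_n$, and it obeys (2.8) with a constant depending only on the uniform one.*

**Theorem 2.4 (Compressible materials).** *Assume (H1)–(H4) and (2.3). For every $T>0$, system (1.1) has a weak solution. It satisfies (2.8), $\rho\tau(F)\in L^2(Q)$, and $p(\rho)\in L^q(Q)$ for some $q>1$.*

*If $\kappa\operatorname{tr}\tau\equiv0$ and $\rho^{\rm in}\det F^{\rm in}=1$ on $\{\rho^{\rm in}>0\}$, then $\rho\det F=1$ almost everywhere on $\{\rho>0\}$.*

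**Theorem 2.5 (Incompressible materials).** *Assume (H1), and let $\kappa\ge0$ be constant. If $\kappa=0$, assume also that $|\tau|^2\le C(1+W)$. Let $v^{\rm in}\in L^2$ be divergence-free and let $W(F^{\rm in})+\sigma(F^{\rm in})\in L^1$. For every $T>0$, the incompressible system has a weak solution.*

*If $\kappa\operatorname{tr}\tau\equiv0$ and $\det F^{\rm in}=1$, then $\det F=1$ almost everywhere.*

**Remark 2.6.** Write $V=\sqrt{FF^\top}$. Hypothesis (H4) holds in each of the following cases.

1. $\kappa=0$, a compaction law, and $|\tau|^2\le C(1+W)$. This includes Hencky's energy $W=g|\log V|^2$, for which $\tau=2g\log V$, and its deviatoric version.
2. $\kappa=0$, a power law, and $|\tau|^2\le C(1+W)^{(\gamma-2)/(\gamma-1)}$, by Young's inequality. An example is $W=(1+|\log V|^2)^{a/2}$ with $0<a\le2-2/\gamma$.
3. $\kappa(s)\ge c(1+s)$ and arbitrary $W$. Under a compaction law, any constant $\kappa>0$ qualifies. The neo-Hookean choice $W=\frac12(|F|^2-d)-\log\det F$ gives a compressible Giesekus model without stress diffusion.

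In the first two cases $W$ is unrestricted on any compact set of deformations, so anisotropic and multi-well energies are allowed.

## 3. Approximate solutions and the energy inequality

### 3.1. Approximate system

*Proof of Lemma 2.2.* Given $v\in C([0,T'];X_N)$, solve

$$\dot\rho=-\rho(\nabla\cdot w+\delta p),\qquad \dot F=(\nabla w-\kappa\tau)F,\tag{3.1}$$

where the dot is the derivative along the flow of $w$. The damping in the first equation resembles pressure-limited growth in tissue models. Every $f\in C^1(Z)$ then satisfies $\dot f=\mathcal Lf:\nabla w-\mathcal R_\delta f$. This gives (2.4) and (2.5).

We check that (3.1) does not blow up. By (H4) and $p(s)=O(s^2)$,

$$|\Sigma/\rho|^2\le C_\delta(1+H+\xi_\delta/\rho).$$

This also holds in the incompressible version, where $p$ is constant. From (2.1) and Young's inequality,

$$\dot H+\frac{\xi_\delta}{2\rho}\le C_\delta\big(1+H+|\nabla w|^2\big).$$

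Thus $H$ and $\int\kappa|\tau|^2dt$ are bounded along characteristics in terms of $\int\|\nabla w\|_\infty^2dt$. In particular $\rho$ stays away from $\rho_*$, so

$$|\dot\sigma|+|\dot\rho/\rho|\le C(1+|\nabla w|+\kappa|\tau|^2).$$

Hence $z$ remains in a compact subset of $Z$. The right-hand side of (3.1) is $C^1$ in $z$. Therefore $z$ is $C^1$ and depends locally Lipschitz continuously on $v$ in the supremum norm.

We determine $v$ from

$$\int\rho\,(\partial_tv+(w\cdot\nabla)v)\cdot\phi+\mathbb V(\nabla v):\nabla\phi+\Sigma(z):\nabla\Phi_N\phi\;dx=0,\qquad\phi\in X_N.\tag{3.2}$$

The mass matrix is invertible because $\rho$ is bounded below. The contraction principle gives a local solution, and (3.2) implies (2.6).

Take $\phi=v$ in (3.2) and add the identity

$$\frac d{dt}\int\rho H=\int\Sigma:\nabla w-\xi_\delta-\delta p\rho H .$$

This yields (2.7). Since $\int\mathbb V(\nabla v):\nabla v\ge\mu\int|\nabla v|^2$, we obtain a bound on $\int\|\nabla w\|_\infty^2dt$ for fixed $N$. So $z$ stays in a compact set, $v$ stays bounded in $X_N$, and the solution extends to $[0,T]$.

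### 3.2. Uniform estimates in $\delta$ and $N$

Inequality (2.7) bounds $\rho$ in $L^\infty L^2$. By the Cauchy–Schwarz inequality it also gives

$$\|\delta\rho p\|_{L^1(Q)}\le C\delta^{1/2},\qquad\|\delta\rho pv\|_{L^1(Q)}\le C\delta^{1/4}.\tag{3.3}$$

For small $\delta$ the mass therefore stays above half of its initial value. Poincaré's inequality, in the form $\|v\|_2\le C(\|\nabla v\|_2+\int\rho|v|)$, now bounds $v$ in $L^2H^1$. Finally,

$$\frac d{dt}\int\rho\sigma\le C\int\rho\,(|\nabla w|+\kappa|\tau|),$$

and the right-hand side is bounded in $L^1(0,T)$. This proves (2.8). ∎

Any family satisfying (2.8) also satisfies (3.3). By (2.2), it has $\sqrt\rho\,\tau$ and $S$ bounded in $L^2(Q)$.

### 3.3. Integrability of the pressure

We use the following consequence of the DiPerna–Lions commutator lemma [15]. Let $v\in L^2H^1$ and write $D_ta=\partial_ta+\nabla\cdot(av)-a\nabla\cdot v$.

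> **Chain rule.** Suppose $a\in L^2(Q;\mathbb R^M)$ satisfies $D_ta=r\in L^1(Q)$ with initial value $a^{\rm in}\in L^2$. If $\Psi\in C^1(\mathbb R^M)$ has bounded gradient, then $D_t\Psi(a)=\nabla\Psi(a)\cdot r$ with initial value $\Psi(a^{\rm in})$.

**Proposition 3.1.** *There is $\theta>0$ such that every $(\delta,\infty)$-solution with $\delta>0$ that obeys (2.8) satisfies $\|p(\rho)\|_{L^{1+\theta}(Q)}\le C$, with $C$ independent of $\delta$.*

*Proof.* Let $h=(1+p(\rho))^\theta$. For small $\theta$, the energy bounds $h$ in $L^\infty L^{12}$. It also controls $\rho h'$:

- under a power law, $\rho|h'|\le Ch$;
- under a compaction law, $\rho|h'|\le C(\rho_*-\rho)^{-1-\alpha\theta}$, which is bounded in $L^\infty L^m$ for some $m>2$, because $\alpha>3$.

Apply the chain rule to truncations of $h$ and remove the truncation. This gives

$$\partial_th+\nabla\cdot(hv)=g:=(h-\rho h')\nabla\cdot v-\delta p\,\rho h'.$$

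Since $\delta p$ is bounded in $L^2(Q)$, the function $g$ is bounded in $L^2L^{12/7}$ under a power law. Under a compaction law it is bounded in $L^2L^r$ for some $r>1$.

Let $\varphi=\nabla\Delta^{-1}(h-\langle h\rangle)$, where $\langle h\rangle$ is the spatial mean. Then $\varphi$ is bounded in $L^\infty W^{1,12}\subset L^\infty(Q)$. The term $\int_Q\rho v\cdot\partial_t\varphi$ is controlled in both cases:

- under a power law, $\partial_t\varphi$ is bounded in $L^2L^4$ and $\rho v$ in $L^2L^{3/2}$;
- under a compaction law, $\partial_t\varphi$ is bounded in $L^2L^{3/2}$ and $\rho v$ in $L^2L^6$.

Also, $\rho v\otimes v$ is bounded in $L^1L^{6/5}$.

For fixed $\delta$ we have $p\in L^2(Q)$. By density we may therefore test (2.6) with $\vartheta(t)\varphi$, where $\vartheta\in C_c^\infty(0,T)$, $0\le\vartheta\le1$ and $\|\vartheta'\|_{L^1}\le2$. Every term other than the pressure is bounded, by the estimates above and (3.3). Letting $\vartheta\uparrow1$, we obtain

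$$\int_Qp\,(1+p)^\theta\le C+\int_Qp\,\langle h\rangle\le C+C\int_Qp .$$

The last term is absorbed on the left. ∎

## 4. Compactness of density and strain

This section proves Lemma 2.3. We pass to subsequences without relabelling, and write $\mathcal R,\xi,Y$ for $\mathcal R_\delta,\xi_\delta,Y_\delta$ with $\delta=\lim\delta_n$. In all three regimes, $\Sigma(z_n)$ is bounded in $L^q(Q)$ for some $q\in(1,2]$.

### 4.1. The limit equations

We may assume that $v_n$ and $w_n$ converge weakly to $v$ in $L^2H^1$, and that $\rho_n\rightharpoonup\rho$ weakly-$*$ in $L^\infty L^2$.

The momenta $\rho_nv_n$ are bounded in $L^\infty L^{4/3}\subset L^\infty H^{-3/4}$. By (2.6), their projections onto $X_{N_n}$ have time derivatives bounded in $L^1H^{-3}$. These projections differ from $\rho_nv_n$ by $o(1)$ in $L^\infty H^{-1}$. The Aubin–Lions–Simon lemma [28], applied also to (2.4), gives

$$\rho_n\to\rho,\qquad \rho_nv_n\to\rho v\qquad\text{in }L^2H^{-1}.\tag{4.1}$$

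Expanding the square, we deduce

$$\int_Q\rho_n|v_n-v|^2\to0.\tag{4.2}$$

Let $(z_n,\nabla w_n)$ generate a Young measure on $\hat Z\times\mathbb R^{d\times d}$, see [5]. At a point $(t,x)$ we use the following notation:

- $\mathbb E$ and $\operatorname{Var}$ are the expectation and variance under this measure;
- $(z,\mathcal G)$ are its coordinates, and $\nu$ is its marginal on $\hat Z$;
- $G=\mathcal G-\nabla v$, so that $\mathbb EG=0$.

By lower semicontinuity,

$$\int_Q\mathbb E\big[Y+\varrho\Lambda+|\mathcal G|^2\big]\le C.\tag{4.3}$$

Let $\mathcal O$ be the space of continuous functions $b$ on $Z$, scalar or matrix-valued, with $|b|\le C\min(1,\varrho)$. By (2.8),

$$\int_Q\rho_n\mathbf 1_{\{\Lambda(z_n)>R\}}\le C/R.\tag{4.4}$$

Hence $\rho=\mathbb E\varrho$. Moreover, for $b\in\mathcal O$, the sequence $b(z_n)$ can be approximated by sequences $\tilde b(z_n)$ with $\tilde b\in C_c^1(Z)$, in every $L^r(Q)$ with $r<\infty$ and uniformly in $n$.

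Define

$$\Sigma^k=\chi_kS-\min(p,k)I\in\mathcal O .$$

Use (4.4), the $L^2$ bound on $\sqrt{\rho_n}\,\tau(F_n)$, and the $L^q$ bound on $p(\rho_n)$. They give

$$\lim_{k\to\infty}\sup_n\|\Sigma(z_n)-\Sigma^k(z_n)\|_{L^r(Q)}=0\qquad\text{for }1\le r<q.\tag{4.5}$$

**Proposition 4.1.** *For $b\in\mathcal O$, the sequence $b_n':=b(z_n)-\mathbb Eb$ tends to zero weakly-$*$ in $L^\infty(Q)$ and strongly in $L^2H^{-1}$.*

*For $b\in C_c^1(Z)$, the convergence holds in $C([0,T];H^{-1})$, and*

$$D_t\mathbb Eb=\mathbb E\big[\mathcal Lb:\mathcal G+b\operatorname{tr}G-\mathcal Rb\big]\tag{4.6}$$

*with initial value $b(z^{\rm in})$. Equivalently, for $f\in C_c^1(Z)$,*

$$\partial_t\mathbb E[\varrho f]+\nabla\cdot(\mathbb E[\varrho f]\,v)=\mathbb E\big[\varrho\,\mathcal Lf:\mathcal G-\varrho\,\mathcal Rf-\delta p\varrho f\big].\tag{4.7}$$

*Identity (4.7) also holds for $f=\theta(H)$, if $\theta\in C^1([0,\infty))$ is eventually constant.*

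*Proof.* For $b\in C_c^1(Z)$, equation (2.5) bounds $\partial_tb(z_n)$ in $L^2H^{-1}$. So $b(z_n)$ is compact in $C([0,T];H^{-1})$, and $b(z_n)w_n\rightharpoonup(\mathbb Eb)v$. Passing to the limit in (2.5) gives (4.6), and the choice $b=\varrho f$ gives (4.7). The statement for $\mathcal O$ follows by approximation.

For the last claim, take $f=\chi_R\theta(H)$ and let $R\to\infty$. The terms containing derivatives of $\chi_R$ are $O(1/R)$ in $L^1(Q)$, by (2.2) and (4.3). The other terms converge by dominated convergence, since $p$ is bounded where $\theta'(H)\ne0$. ∎

### 4.2. Oscillations of the velocity gradient

The next result identifies the correlation between the velocity gradient and the state. Put $\omega=(2\mu+\lambda)^{-1}$ in regimes (I) and (II), and $\omega=0$ in regime (III).

**Proposition 4.2.** *We have $\operatorname{Var}\Sigma\in L^1(Q)$. For almost every $(t,x)$ there is a nonnegative symmetric bilinear form $\mathfrak a$ on $L^2(\nu;\mathbb R^{d\times d})$ such that*

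1. *$\mathfrak a(b,b)\le C\operatorname{Var}b$ for all $b$;*
2. *$\mathbb E[b:G]=-\mathfrak a(b,\Sigma)$ for all $b$;*
3. *in regime (II), $\mathfrak a(fI,fI)=\omega\operatorname{Var}f$ for all scalar $f$.*

*Proof.* **Step 1: multipliers.** Let $B$ be the Fourier multiplier with symbol

$$B(k)=|k|^{-2}\big(\mu^{-1}(I-\hat k\otimes\hat k)+\omega\,\hat k\otimes\hat k\big),\qquad \hat k=k/|k|,\qquad B(0)=0 .$$

It inverts the Lamé operator in regimes (I) and (II), and the Stokes operator in regime (III). Set

$$\mathcal N_n=\Phi_{N_n}B^{1/2}\,\nabla\cdot\,,\qquad\mathcal M_n=\mathcal N_n^*\mathcal N_n .$$

By the Mikhlin theorem, these operators are uniformly bounded on $L^r$ for $1<r<\infty$. They converge strongly as $n\to\infty$.

The symbols $a_n$ of $\mathcal N_n$ satisfy $|a_n(k+l)-a_n(k)|\le C(1+|l|)/(1+|k|)$. Consequently, for smooth $\zeta$,

$$\|\mathcal N_n(\zeta f)-\zeta\mathcal N_nf\|_{L^2}\le C_\zeta\|f\|_{H^{-1}}.\tag{4.8}$$

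**Step 2: the form.** Choose a countable $\mathbb Q$-vector space $\mathcal O_0\subset\mathcal O$ of matrix-valued functions. We require it to contain all $\chi_kS$ and $\min(p,k)I$ with $k\in\mathbb N$. We also require it to contain uniformly dense sets of compactly supported functions and of compactly supported multiples of $I$.

After a diagonal extraction, define $\mathfrak a(b,c)$ for $b,c\in\mathcal O_0$ as the weak $L^2(Q)$ limit of $\mathcal N_nb_n'\cdot\mathcal N_nc_n'$. By (4.8) and Proposition 4.1,

$$\int_Q\zeta\,\mathfrak a(b,c)=\lim_n\int_Q\zeta\,b_n':\mathcal M_nc_n',\qquad\int_Q\zeta^2\mathfrak a(b,b)=\lim_n\|\mathcal N_n(\zeta b_n')\|^2_{L^2(Q)}.\tag{4.9}$$

Plancherel's theorem gives property 1 on $\mathcal O_0$. It also gives property 3, because in regime (II) we have $\|\mathcal N_n(fI)\|_2^2=\omega\|f-\langle f\rangle\|_2^2$.

At almost every point, $\mathcal O_0$ plus the constants is dense in $L^2(\nu)$. Thus $\mathfrak a$ extends by continuity, and properties 1 and 3 persist.

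**Step 3: the momentum equation.** We claim that, for $b\in\mathcal O$ and $\zeta\in C_c^\infty(Q)$,

$$\int_Q\zeta\,b_n':\big(\nabla w_n+\mathcal M_n\Sigma(z_n)\big)\to0.\tag{4.10}$$

The bracket is bounded in $L^q(Q)$, so it suffices to treat $b\in C^1_c(Z)$. Test (2.6) with

$$\phi_n=\Phi_{N_n}B\,\nabla\cdot(\zeta b_n').$$

This field is bounded in $L^\infty W^{1,r}$ for every finite $r$, and it tends to zero uniformly by Proposition 4.1. By (2.5) and (4.6), $\partial_t\phi_n$ is bounded in $L^2L^6$. These bounds make $\phi_n$ admissible by density. They also show that

$$A_n=\partial_t\phi_n+(w_n\cdot\nabla)\phi_n\quad\text{is bounded in }L^2L^4 .$$

By the definition of $B$, the right-hand side of (2.6) is minus the integral in (4.10). The term $\delta_n\rho_np(\rho_n)v_n\cdot\phi_n$ tends to zero in $L^1$, by (3.3). It remains to show that $\int_Q\rho_nv_n\cdot A_n\to0$.

Let $\tilde v$ be a smooth field. Testing (2.4) with $\tilde v\cdot\phi_n$ gives

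$$\int_Q\rho_n\tilde v\cdot A_n=-\int_Q\rho_n\phi_n\cdot\big(\partial_t\tilde v+(w_n\cdot\nabla)\tilde v-\delta_np(\rho_n)\tilde v\big)\to0 .$$

On the other hand,

$$\int_Q\rho_n|v_n-\tilde v||A_n|\le\|\sqrt{\rho_n}(v_n-\tilde v)\|_{L^2(Q)}\,\|\sqrt{\rho_n}\|_{L^\infty L^4}\,\|A_n\|_{L^2L^4}.$$

By (4.2), the upper limit of this expression is at most $C\|v-\tilde v\|_{L^2H^1}$. Since $\tilde v$ is arbitrary, (4.10) follows.

The sequence $\mathcal M_n\mathbb E\Sigma^k$ converges strongly in $L^2(Q)$, so its pairing with $\zeta b_n'$ vanishes in the limit. Combining (4.5), (4.9) and (4.10), we obtain, for $b\in\mathcal O_0$,

$$\mathbb E[b:G]=-\lim_{k\to\infty}\mathfrak a(b,\Sigma^k)\qquad\text{in }\mathcal D'(Q).\tag{4.11}$$

**Step 4: the variance of the stress.** In regimes (I) and (III), we already have $\mathbb E|\Sigma|^2\in L^1(Q)$.

In regime (II), put $p^j=\min(p,j)$. For $k\ge j$, both $p^j$ and $p^k-p^j$ are nondecreasing functions of $p$, so their covariance is nonnegative. Properties 1 and 3 then give

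$$-\mathfrak a(p^jI,\Sigma^k)\ge\omega\operatorname{Var}p^j-C\big(\operatorname{Var}p^j\;\mathbb E|S|^2\big)^{1/2}.$$

Insert this in (4.11) with $b=p^jI$, and use $|\mathbb E[p^j\operatorname{tr}G]|\le C(\operatorname{Var}p^j\,\mathbb E|G|^2)^{1/2}$. We find

$$\operatorname{Var}p^j\le C\,\mathbb E\big[|G|^2+|S|^2\big].$$

Letting $j\to\infty$ shows that $\operatorname{Var}p\in L^1(Q)$.

In all regimes, $\Sigma-\Sigma^k=(1-\chi_k)S-(p-k)_+I$ and $\operatorname{Var}(p-k)_+\le\operatorname{Var}p$. By dominated convergence, $\operatorname{Var}(\Sigma-\Sigma^k)\to0$ in $L^1(Q)$. Hence (4.11) gives property 2 on $\mathcal O_0$. It extends to $L^2(\nu)$ by density. ∎

Write $\Gamma=\mathfrak a(\Sigma,\Sigma)\ge0$. Proposition 4.2 implies

$$\mathbb E[\Sigma:G]=-\Gamma,\qquad|\mathbb E[b:G]|\le C\sqrt{\Gamma\operatorname{Var}b}.\tag{4.12}$$

The first identity says that oscillations of the elastic stress can only lose energy to viscosity. It is the sign needed for the comparison of balance laws.

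### 4.3. Strong convergence of the state

**Proposition 4.3.** *For almost every $(t,x)$, the measure $\nu$ is a Dirac mass.*

*Proof.* Fix $R\ge1$. Constants may depend on $R$, and on $\delta$ in regime (I), unless we say otherwise.

**Step 1: the defect.** Set

$$K=\{\Lambda\le2R\},\qquad O=\hat Z\setminus\{\Lambda<4R\},\qquad\tilde\chi=\chi_{4R},\qquad\iota(z)=\tilde\chi(z)\,(1,\varrho,F).$$

Define

$$m=\mathbb E[\varrho\chi_R],\qquad\mathcal V=\mathbb E|\iota|^2-|\mathbb E\iota|^2,\qquad\mathcal U=\mathbb E[(1-\tilde\chi)\varrho H],\qquad\mathcal E=\mathcal V+\mathcal U .$$

Note that $0\le m\le C\nu(K)$.

Let $g$ be Lipschitz with compact support in $Z$. For $z'\in K$ and $z\in\hat Z$,

$$\mathbf 1_O(z)+|g(z)-g(z')|\le C_g|\iota(z)-\iota(z')|.\tag{4.13}$$

If $\tilde\chi(z)\le\frac12$, this follows from the first component of $\iota$. Otherwise $|z-z'|\le C|\iota(z)-\iota(z')|$, and we use that $K$ has positive distance from $O\cap Z$.

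Square (4.13) and integrate it against $\nu\otimes\nu$ over $\hat Z\times K$. This gives

$$\nu(K)\big(\nu(O)+\operatorname{Var}g\big)\le C_g\mathcal V .$$

Put $\Sigma_c=\varrho\mathcal L(\tilde\chi H)$ and

$$\mathcal D=\nu(O)+\operatorname{Var}\mathcal L\iota+\operatorname{Var}\mathcal R\iota+\operatorname{Var}\Sigma_c+\operatorname{Var}(\tilde\chi S).$$

All four functions here are Lipschitz and compactly supported, so

$$m\,\mathcal D\le C\,\mathcal V.\tag{4.14}$$

We also need an elementary inequality. If $|g|\le M$ on a set $A$, then for every Borel set $A'$,

$$\nu(A)\,\mathbb E[\mathbf 1_{A'}|g|^2]\le4\operatorname{Var}g+2M^2\nu(A').\tag{4.15}$$

It follows by integrating $|g(z)|^2\le2|g(z)-g(z')|^2+2M^2$ over $A'\times A$.

**Step 2: comparison of the two balances.** Equation (4.6) gives the balance of $\mathbb E|\iota|^2$. The chain rule gives that of $|\mathbb E\iota|^2$. Subtracting them and using $\mathbb EG=0$, we find

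$$D_t\mathcal V=\mathbb E\big[2(\iota-\mathbb E\iota)\cdot(\mathcal L\iota:\mathcal G-\mathcal R\iota)+|\iota-\mathbb E\iota|^2\operatorname{tr}G\big],\qquad\mathcal V|_{t=0}=0 .$$

Split $\mathcal G=\nabla v+G$. The coefficient of $G$ is bounded by $C|\iota-\mathbb E\iota|$, so by (4.12) it contributes at most $C\sqrt{\Gamma\mathcal V}$. The remaining terms are covariances of $\iota$ with $\mathcal L\iota:\nabla v$ and with $\mathcal R\iota$. Therefore

$$D_t\mathcal V\le\tfrac14\Gamma+C(1+|\nabla v|)(\mathcal V+\mathcal D).\tag{4.16}$$

**Step 3: the energy of large states.** Choose $\theta_k\in C^1([0,\infty))$, increasing with $k$, with $0\le\theta_k'\le1$. Let $\theta_k$ be the identity on $[0,k]$ and constant on $[2k,\infty)$.

For large $k$ we have $(1-\tilde\chi)\theta_k(H)=\theta_k(H)-\tilde\chi H$. So (4.7) applies to this function, which vanishes outside $O$. The quantities

$$\mathcal U_k=\mathbb E[(1-\tilde\chi)\varrho\,\theta_k(H)]$$

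belong to $L^2(Q)$ and increase to $\mathcal U$. By (2.1) and (4.7), $D_t\mathcal U_k$ is an integrable function bounded above by

$$J_k:=\mathbb E\big[(\theta_k'(H)\Sigma-\Sigma_c):\mathcal G\big]-\mathbb E\big[\mathbf 1_O\theta_k'(H)\xi\big]+C\nu(O)+C\,\mathcal U_k|\nabla v| .$$

Let $J$ be the pointwise limit of $J_k$. Since $\Sigma=\Sigma_c$ outside $O$, (4.12) gives

$$J\le-\tfrac34\Gamma-\mathbb E[\mathbf 1_O\xi]+|\nabla v|\,\mathbb E[\mathbf 1_O|\Sigma|]+C(1+|\nabla v|)(\mathcal U+\mathcal D).\tag{4.17}$$

We claim that, on the set $\{\mathcal U\le1\}$,

$$\mathbb E[\mathbf 1_O|\Sigma|^2]\le C\big(\Gamma+\mathbb E[\mathbf 1_O\xi]+\mathcal U+\mathcal D\big).\tag{4.18}$$

For $S$, this follows from (2.2) and $\varrho H\le(1-\tilde\chi)\varrho H+C$. For the pressure, regime (I) is covered by $\delta p^2\le\xi$, and in regime (III) the pressure is constant.

In regime (II), the bound $\mathcal U\le1$ implies $\mathbb E[\varrho\psi]\le C$. By Chebyshev's inequality, $p\le C$ on a set of $\nu$-measure at least $\frac12$. Hence (4.15) gives

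$$\mathbb E[\mathbf 1_Op^2]\le C\big(\operatorname{Var}p+\nu(O)\big).$$

By Proposition 4.2,

$$\omega\operatorname{Var}p=\mathfrak a(S-\Sigma,S-\Sigma)\le2\Gamma+C\operatorname{Var}(\tilde\chi S)+C\,\mathbb E[\mathbf 1_O|S|^2].$$

This proves (4.18).

For every $\varepsilon>0$,

$$|\nabla v|\,\mathbb E[\mathbf 1_O|\Sigma|]\le\varepsilon\,\mathbb E[\mathbf 1_O|\Sigma|^2]+C_\varepsilon\nu(O)|\nabla v|^2 .$$

Choose $\varepsilon$ so small that the terms $\Gamma$ and $\mathbb E[\mathbf 1_O\xi]$ in (4.18) are absorbed by the negative terms in (4.17). Add (4.16), multiply by $m$, and use (4.14). The result is

$$m\,(D_t\mathcal V+J)\le C_R(1+|\nabla v|^2)\,\mathcal E\qquad\text{on }\{\mathcal E\le1\}.\tag{4.19}$$

**Step 4: integration.** Let $f$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $\eta\in(0,1)$, set $f_\eta(s)=f(\eta\log s)$ for $s>0$, and $f_\eta(s)=0$ otherwise. Then:

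- $f_\eta'$ has compact support in $(0,1)$;
- $0\le sf_\eta'(s)\le C\eta$;
- $f_\eta\to\mathbf 1_{(0,\infty)}$ pointwise as $\eta\to0$.

Apply (4.7) to $\chi_R$, and use (2.2) and (4.3). The $L^1$ function $\partial_tm+\nabla\cdot(mv)$ is then bounded above by some $r_R\ge0$ with

$$\|r_R\|_{L^1(Q)}\le C_0/R,\qquad C_0\text{ independent of }R .$$

Now apply the chain rule to $m\,f_\eta(\mathcal V+\mathcal U_k)$, viewed as a function of $m$, $\mathbb E\iota$, $\mathbb E|\iota|^2$ and $\mathcal U_k$. The first three are bounded, so this function may be taken to have bounded gradient. Its initial value is zero, because $\tilde\chi=1$ on the support of $\chi_R$. For almost every $t$,

$$\int m\,f_\eta(\mathcal V+\mathcal U_k)(t)\,dx\le\frac{C_0}R+\int_0^t\!\!\int m\,f_\eta'(\mathcal V+\mathcal U_k)\,(D_t\mathcal V+J_k).$$

By (4.15) with $A=K$, we have $m\,\mathbb E|\Sigma|^2\le C(1+\operatorname{Var}\Sigma)\in L^1(Q)$. Together with (4.3), this allows us to let $k\to\infty$ by dominated convergence. Using (4.19), we obtain

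$$\int m\,f_\eta(\mathcal E)(t)\,dx\le\frac{C_0}R+C_R\,\eta\int_Q(1+|\nabla v|^2).$$

Letting $\eta\to0$ gives

$$\int_Qm\,\mathbf 1_{\{\mathcal E>0\}}\le C_0T/R .$$

If $m>0$ and $\mathcal V=0$, then (4.13) shows that $\nu$ is a Dirac mass. Let $\Omega\subset Q$ be the set where $\nu$ is not a Dirac mass. We have shown that

$$\int_\Omega\mathbb E[\varrho\chi_R]\le C_0T/R .$$

Letting $R\to\infty$ gives $\rho=0$ almost everywhere on $\Omega$. But $\mathbb E\varrho=0$ forces $\nu=\delta_\infty$. Hence $\Omega$ is a null set. ∎

### 4.4. Conclusion of the proof

By Proposition 4.3, $z_n$ converges in measure in $\hat Z$. Its limit is $(\rho,F)$ on $\{\rho>0\}$, which defines $F$ there. On the vacuum set we put $F=I$.

Along a subsequence, $\rho_n\to\rho$ in $L^1(Q)$ and almost everywhere. By (4.2), $(F_n,v_n)\to(F,v)$ almost everywhere on $\{\rho>0\}$. By (4.5), $\Sigma(z_n)\to\Sigma(z)$ in $L^1(Q)$.

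Since $\nu$ is a Dirac mass and $\mathbb EG=0$, identity (4.6) becomes (2.5). The convective terms in (2.4) and (2.6) converge by (4.1).

In regime (II), the damping terms vanish by (3.3). In regime (I), we have $\rho p\le C(1+p^{3/2})$, and $p(\rho_n)$ is bounded in $L^2(Q)$. Thus $\sqrt{\rho_np(\rho_n)}$ converges strongly in $L^2(Q)$. Also, $\sqrt{\rho_np(\rho_n)}\,v_n$ is bounded in $L^2(Q)$ and converges weakly to $\sqrt{\rho p(\rho)}\,v$. Both damping terms therefore converge.

Finally, (2.7) and (2.8) pass to the limit by Fatou's lemma and weak lower semicontinuity. This proves Lemma 2.3. ∎

## 5. The limits $N\to\infty$ and $\delta\to0$

### 5.1. Approximation of the data

Every datum satisfying (2.3) is the limit of a convergent sequence of smooth data.

First replace $z^{\rm in}$ by $(1/j,I)$ wherever $\rho^{\rm in}=0$ or $\Lambda(z^{\rm in})>j$. In the incompressible version, use $(1,I)$ instead. The relevant integrals converge as $j\to\infty$, by dominated convergence.

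The new state takes values in a compact subset of the connected open set $Z$. Approximate it by step functions on small cubes, and join their values by paths across thin layers. This gives smooth approximations with values in a fixed compact subset of $Z$. In the incompressible version we approximate only $F$.

Finally, choose trigonometric polynomials $v_j^{\rm in}$ with $\sqrt{\rho_j^{\rm in}}\,v_j^{\rm in}\to\sqrt{\rho^{\rm in}}\,v^{\rm in}$ in $L^2$. In the incompressible version, choose them divergence-free.

### 5.2. Compressible materials

*Proof of Theorem 2.4.* Take the data above and a sequence $\delta_j\downarrow0$. For fixed $j$, Lemma 2.2 provides $(\delta_j,N)$-solutions for all large $N$. Regime (I) of Lemma 2.3 then gives a $(\delta_j,\infty)$-solution.

These solutions satisfy (2.8) uniformly in $j$. By Proposition 3.1, their pressures are bounded in $L^{1+\theta}(Q)$. Regime (II) of Lemma 2.3 therefore gives a weak solution with the stated integrability.

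Suppose now that $\kappa\operatorname{tr}\tau\equiv0$. Both $\mathcal L$ and $\mathcal R_0$ annihilate $\varrho\det F$. Let $g\ge0$ be smooth and bounded, vanishing only at $1$. Use (2.5) with $b=\varrho\chi_R\,g(\varrho\det F)$ and integrate in space. By (2.2) and the assumption on the data,

$$\int\rho\,\chi_R(z)\,g(\rho\det F)(t)\,dx\le C/R\qquad\text{for almost every }t .$$

Letting $R\to\infty$ proves the last assertion. ∎

### 5.3. Incompressible materials

*Proof of Theorem 2.5.* Fix any compaction law with $\rho_*=2$. Then (H1)–(H4) hold. The choice of law is irrelevant, because $p(1)$ and $\psi(1)$ are constants.

Apply Lemma 2.2 to the data of Section 5.1, with $N_j\to\infty$ so large that $v_j^{\rm in}\in X_{N_j}$. Regime (III) of Lemma 2.3 gives a weak solution. The assertion on $\det F$ follows as in Section 5.2. ∎

## 6. Concluding Remarks

For the Eulerian model (1.1), compactness of the strain requires neither convexity nor a regularising gradient term. Two facts suffice: oscillations of the elastic stress lose energy to viscosity, and the shear stress is square-integrable. The latter comes from the stored energy up to Hencky growth, and from creep for any growth. Strong convergence of the initial state is used in an essential way. For the evolution of oscillations already present in the data, see [30].

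The general existence problem remains open in one important case. For a solid without creep whose energy grows polynomially, such as the neo-Hookean Kelvin–Voigt solid, the Cauchy stress is only bounded in $L^1$. It may concentrate, and our argument does not exclude this.

We have not treated boundaries, uniqueness, or the possible formation of vacuum. Nor have we optimised the exponents in (H2). For fluids without elasticity, smaller values of $\gamma$ are known to be admissible [16, 19].
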